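# A Converse to the Good Reduction Theorem for Shimura Varieties

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $p$ be a prime, let $k:=\overline{\mathbb F}_p$, let $W:=W(k)$, and let $L:=W[1/p]$, with Frobenius $\sigma$. Let $(\mathbf G,X)$ be a Shimura datum of Hodge type, embedded in the Siegel datum of a symplectic space $V_{\mathbb Q}$. We fix an embedding of its reflex field into $L$, so we work at a prime of the reflex field that is unramified over $p$. Let $G:=\mathbf G_{\mathbb Q_p}$, and let $K$ be an arbitrary compact open subgroup of $G(\mathbb Q_p)$. Let $K^p\subset\mathbf G(\mathbb A_f^p)$ be a compact open subgroup that preserves a lattice of $V_{\mathbb Q}$ and acts trivially on it modulo an integer $N\ge3$ prime to $p$. Let $S$ be the base change to $L$ of the Shimura variety of level $KK^p$.

A *model* of $S$ is a flat, separated $W$-scheme $Y$ of finite type with generic fibre $S$, such that every special point of $S$ over a finite extension $F$ of $L$ extends to an $O_F$-point of $Y$. We say that $S$ has *good reduction* if it has a smooth model. It has *semistable reduction* if it has a regular model whose special fibre is a reduced divisor with normal crossings.

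The condition on special points prevents one from simply deleting singularities. It holds if $Y$ is proper, if $Y$ belongs to a tower with the extension property of [Mi], or if $Y$ is the complement of the horizontal boundary in a compactification with normal crossings (see Lemma 2.3). We assume neither a moduli interpretation of $Y$ nor a Hecke action on it.

**Question 1.1.** For which $K$ does $S$ have good (resp., semistable) reduction?

The following is known.

*(i)* If $K$ is hyperspecial, then $S$ has good reduction, as predicted by Langlands [L] (see [V1], [Ki], [KM], and also [MY]).

*(ii)* For modular curves, only hyperspecial and Iwahori levels occur. This follows from the spectral decomposition of their cohomology (see [HPR, Sec. 1]).

*(iii)* If $K$ is parahoric, then one has the particular model of [KP]. Under tameness and simplicity hypotheses, He, Pappas, and Rapoport [HPR] determined when its local model is smooth or semistable. Other semistable models can be obtained by modifying it (see e.g. [YZZ]).

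The question for arbitrary levels and arbitrary models is raised in [HPR, Sec. 1], where a generalization of (ii) to other Shimura varieties is described as seeming "out of reach". We prove such a generalization.

Let $H$ be the product of those $\mathbb Q_p$-simple factors of $G^{\rm ad}$ on which the Hodge cocharacter is nontrivial. Let $H^{\rm sc}$ be its simply connected cover, and let $K^{\rm sc}$ be the inverse image of $K$ in $H^{\rm sc}(\mathbb Q_p)$.

**Theorem 1.2.** *Assume that $S$ has good reduction.*

*(a) The group $H$ is unramified. The group $K$ fixes exactly one point of the building of $H$ over $\mathbb Q_p$, and this point is hyperspecial.*

*(b) If $p\ge7$, then $K^{\rm sc}$ is hyperspecial.*

**Theorem 1.3.** *Assume that $p\ge7$, that $H$ is quasi-split, and that $S$ has semistable reduction. Then $K^{\rm sc}$ contains the pro-$p$ radical of an Iwahori subgroup. If $H$ is split, then $K^{\rm sc}$ is parahoric.*

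The next corollary applies, for instance, to Siegel, Hilbert–Siegel, and ${\rm GSpin}(n,2)$ Shimura varieties ($n\ge1$).

**Corollary 1.4.** *Assume that $p\ge7$, that $\mathbf G^{\rm ad}_{\mathbb R}$ has no compact factor, and that $\mathbf G^{\rm der}$ is simply connected and is the kernel of the similitude character. Then $S$ has good reduction if and only if $K$ is hyperspecial. If $G$ is split and $S$ has semistable reduction, then $K$ is parahoric.*

Theorem 1.2 fails at ramified primes of the reflex field, because of the exotic good reduction described in [HPR]. We do not decide part (b) for $p\le5$ (cf. Remark 4.2), nor do we classify the semistable levels when $H$ is not split.

Section 2 constructs special points and extends the universal abelian schemes near their reductions. Section 3 shows that semistability forces $K$ to contain many tame inertia elements. Section 4 studies the compact groups with this property. The theorems are proved in Section 5. We use Bruhat–Tits theory as presented in [KaP].

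## 2. Special Points

Let $V:=V_{\mathbb Q}\otimes\mathbb Q_p$. Let $\{\mu\}$ be the class of Hodge cocharacters. Its members have weights $0$ and $1$ on $V$, with weight $1$ corresponding to the Lie algebra of the abelian variety.

Each $K$-stable lattice $\Lambda\subset V$ defines a polarized abelian scheme $A_\Lambda$ over $S$ with level $N$ structure, and inclusions of lattices define isogenies. We fix one of these abelian schemes and call it $A$. It gives a finite morphism $S\to\mathcal M_L$, where $\mathcal M$ is a moduli scheme over $W$ of polarized abelian schemes with level $N$ structure. We also fix a prime $\ell\ne p$.

A *framed point* is a point $x\in S(F)$, with $F/L$ finite, together with a geometric point above it at infinite level at $p$. The framing identifies $V_p(A_x)$ with $V$. We thus get a representation $\rho_x:{\rm Gal}_F\to K$ and a subspace $\xi(x)\subset V\otimes\mathbb C_p$, its part of Hodge–Tate weight $1$.

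Let $T$ be a maximal torus of $G$, and let $\mu\in\{\mu\}$ be a cocharacter of $T$, defined over a finite extension $E$ of $\mathbb Q_p$. Let $R:={\rm Res}_{O_E/\mathbb Z_p}\mathbb G_m$, and let $r_\mu:R_{\mathbb Q_p}\to T$ be the norm of $\mu$. Let $\psi:{\rm Gal}_{EL}\twoheadrightarrow O_E^\times$ be the Lubin–Tate character, and put $\rho_\mu:=r_\mu\circ\psi$.

The following is a variant of [LR, 5.12]. We prove it using the generic tori of [PR].

**Proposition 2.1.** *There is a framed special point $x\in S(F)$, with $F\supset EL$, such that $A_x$ has good reduction and $\rho_x=\rho_\mu|{\rm Gal}_F$.*

*Proof.* Let $\mathbf E\subset\mathbb C$ be a number field that contains the reflex field and splits $\mathbf G$. For each conjugacy class $c$ of the Weyl group, choose a prime of $\mathbf E$ with completion $\mathbb Q_{\ell_c}$ and an unramified maximal torus of type $c$ over this completion. We take the $\ell_c$ distinct and different from $p$.

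By weak approximation of regular elements of ${\rm Lie}(\mathbf G)$, there is a maximal torus $\mathbf T$ of $\mathbf G$ that is conjugate to $T$ over $\mathbb Q_p$, is conjugate to the chosen torus over each $\mathbb Q_{\ell_c}$, and is such that some $h\in X$ factors through $\mathbf T_{\mathbb R}$. The group ${\rm Gal}_{\mathbf E}$ acts on $X_*(\mathbf T)$ through a subgroup of the Weyl group that meets every conjugacy class, hence through the whole Weyl group.

We can therefore extend our embedding of the reflex field to $\overline{\mathbb Q}\to\overline L$ in such a way that $(\mathbf T,\mu_h)$ becomes $G(\mathbb Q_p)$-conjugate to $(T,\mu)$. By the reciprocity law of complex multiplication, a $G(\mathbb Q_p)$-translate of the point defined by $h$ has the required properties over a sufficiently large $F$. ∎

For a framed point $x$ with good reduction, let $D(\Lambda)$ be the $W$-dual of the contravariant Dieudonné module of the reduction of $A_{\Lambda,x}$. These modules are lattices in one isocrystal $(D,\varphi)$, with slopes in $[-1,0]$. The quotient $D(\Lambda)/\varphi^{-1}D(\Lambda)$ is the Lie algebra of the reduction.

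**Lemma 2.2.** *Let $x$ be as in Proposition 2.1. Let $\varpi$ be a uniformizer of $E$, and put $\beta:=N_{EL/L}(\mu(\varpi))\in T(L)$. There is an isomorphism $D\cong V\otimes L$ under which*
$$D(\Lambda)=\Lambda\otimes W\quad\text{and}\quad\varphi^{-1}D(\Lambda)=\beta(\Lambda\otimes W)$$
*for every $K$-stable lattice $\Lambda$ such that $\Lambda\otimes W$ is stable under $r_\mu(R(W))$.*

*Proof.* Let $\mathfrak S:=W[[u]]$. Kisin's functor $\mathfrak M$ is a tensor functor from lattices in crystalline representations of ${\rm Gal}_F$ to finite free $\mathfrak S$-modules with Frobenius. It is exact on the punctured spectrum of $\mathfrak S$ (see [Ki, 1.2.1] and [KP, 3.3.2]). For the Tate module $\Lambda$ of a $p$-divisible group over $O_F$, one has naturally $\sigma^*(\mathfrak M(\Lambda)/u)=D(\Lambda)$ (see [KM, 2.12], which includes $p=2$).

Since $R$ is smooth, the lattices in the statement are algebraic representations of $R$. Apply $\mathfrak M$ to all such representations, with ${\rm Gal}_F$ acting through $\psi$. We get an $R$-torsor on the punctured spectrum of $\mathfrak S$, that is, a line bundle on the complement of the closed points of ${\rm Spec}(\mathfrak S\otimes_{\mathbb Z_p}O_E)$. This ring is a product of regular local rings of dimension $2$, so the torsor is trivial.

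A trivialization gives tensor isomorphisms $\mathfrak M(\Lambda)\cong\Lambda\otimes\mathfrak S$, hence $D(\Lambda)\cong\Lambda\otimes W$. Under them $\varphi^{-1}=b\sigma^{-1}$ for a single $b\in R(L)=(E\otimes L)^\times$. For the Lubin–Tate group, the Lie algebra has dimension $1$ and carries the tautological action of $O_E$. So, up to $R(W)$, the element $b$ is $\varpi$ in the factor $EL$ and $1$ in the other factors. The image of this element under $r_\mu$ is $\beta$. ∎

**Lemma 2.3.** *Let $Y$ be a regular, flat $W$-scheme of finite type that contains $S$ as the complement of a divisor with normal crossings. Let $x\in S(F)$ be such that $A_x$ has good reduction, and assume that $x$ specializes to $z\in Y(k)$.*

*Then $z$ has an open neighbourhood $Y_0$, with generic fibre contained in $S$, to which $V_\ell(A)$ extends as a lisse sheaf. If $Y$ is smooth over $W$, then all the $A_\Lambda$ and the isogenies between them extend to $Y_0$.*

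*Proof.* Let $t_1,\dots,t_n$ be regular parameters of the strict henselization of $Y$ at $z$, such that the divisor is $t_1\cdots t_s=0$. Because of the level $N$ structure, $A$ has semistable reduction along each $t_i=0$ (Raynaud's criterion, [Gr, 4.7]). By Abhyankar's lemma, the local monodromy of $V_\ell(A)$ is then a unipotent representation of $\mathbb Z_\ell(1)^s$. Let $N_1,\dots,N_s$ be its logarithms.

For $i\le s$, let $m_i>0$ be the valuation of $t_i$ at $x$. For $i>s$, put $m_i:=1$. Good reduction at $x$ gives $\sum_{i\le s}m_iN_i=0$. Hence $A$ has good reduction at the monomial valuation with weights $m_i$, by the Néron–Ogg–Shafarevich criterion. This valuation extends uniquely to each field obtained by adjoining $\ell$-power roots of the $t_i$, so its decomposition group maps onto $\mathbb Z_\ell(1)^s$.

The residue field of the valuation is finitely generated over $k$. The Galois group of such a field acts semisimply on the $\ell$-adic Tate module of an abelian variety (see [D, 3.4.1(iii)]). Therefore all $N_i$ vanish.

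Thus $A$ has good reduction along every component of the divisor through $z$. None of these components is horizontal, because $S\to\mathcal M_L$ is finite. Let $Y_0$ be the complement of the other components. The Zariski–Nagata theorem extends $V_\ell(A)$ to $Y_0$.

Now let $Y$ be smooth. Vasiu's purity theorem [V2, Thm. 1.3] states that, on a smooth $W$-scheme, an abelian scheme extends across any closed subset of the special fibre that has codimension at least $2$ in the total space. It applies to each $A_\Lambda$. Homomorphisms extend by [FaC, I.2.7]. ∎

## 3. Ordinary Points

In Sections 3 and 4 we assume that $H$ is quasi-split and that $p\ge7$.

Let $B$ be a Borel subgroup of $H$, and let $T$ be a maximal torus of $G$ whose image lies in $B$. Let $\mu\in X_*(T)$ be the $B$-dominant member of $\{\mu\}$. It is defined over an unramified extension $E$ of $\mathbb Q_p$, say of degree $f$. Put
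$$q:=p^f,\qquad\nu:=\frac1f\sum_{i=0}^{f-1}\sigma^i\mu .$$
Let $P=MU$ be the parabolic subgroup of $G$ such that $M$ centralizes $\nu$ and $\nu$ has positive weights on ${\rm Lie}(U)$. All $\sigma^i\mu$ are dominant, so they are central in $M$. For the same reason, $P(\mathbb Q_p)$ is the stabilizer in $G(\mathbb Q_p)$ of the weight $1$ space $\xi_0\subset V\otimes E$ of $\mu$.

Let $\zeta\in O_E^\times$ have order $q-1$, and put $t:=r_\mu(\zeta)$. For an absolute root $\alpha$ we have
$$\alpha(t)=\zeta^{\sum_i\varepsilon_ip^i},\qquad\varepsilon_i:=\langle\alpha,\sigma^i\mu\rangle .\tag{1}$$
The $\varepsilon_i$ lie all in $\{0,1\}$ or all in $\{0,-1\}$. So $t$ has no eigenvalue $1$ on ${\rm Lie}(U)$, and $U(\mathbb Q_p)$ acts simply transitively by conjugation on $tU(\mathbb Q_p)$.

On $X_*(T)_{\mathbb Q}$ we use the form $(\lambda,\lambda'):=\sum_\chi\langle\chi,\lambda\rangle\langle\chi,\lambda'\rangle$, where $\chi$ runs through the weights of $V$ with multiplicity. It is positive definite and invariant under the Weyl group and the Galois group.

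For an abelian variety in characteristic $p$, let $s$ be the sum of the squares of its Newton slopes. If $A_x$ has good reduction, we write $s(x)$ for the value of $s$ on this reduction. The next lemma is a form of the Hodge–Newton decomposition (cf. [Ka], [Mo]).

**Lemma 3.1.** *Let $x$ be a framed point with good reduction. Then $s(x)\le(\nu,\nu)$. If equality holds, then there is a $g\in G(\mathbb Q_p)$ such that $\xi(x)=g\xi_0$ and such that $g^{-1}\rho_xg$ takes values in $P$ and has projection $\rho_\mu$ to $M$.*

*Proof.* The representation $\rho_x$ is crystalline with values in $G$. So over $\overline L$ the slope filtration and the Hodge filtration of $D$ are defined by (rational) cocharacters $-\nu'$ and $-\mu'$ of $G$. Here $\mu'\in\{\mu\}$ (see [CS, Sec. 2]), and the class of $\nu'$ is defined over $\mathbb Q_p$. By the Bruhat decomposition we may assume that both lie in $X_*(T)_{\mathbb Q}$ and that $\nu'$ is dominant. We have $s(x)=(\nu',\nu')$.

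Let $D_r\subset D$ be the part of slopes at most $-r$. Weak admissibility, applied to $D_r$, gives
$$\sum_{\langle\chi,\nu'\rangle\ge r}\langle\chi,\nu'\rangle\le\sum_{\langle\chi,\nu'\rangle\ge r}\langle\chi,\mu'\rangle .$$
Integration over $0\le r\le1$ gives the first inequality in
$$(\nu',\nu')\le(\nu',\mu')\le(\nu',\mu)=(\nu',\nu).\tag{2}$$
The second inequality follows from dominance, and the equality from Galois invariance. The Cauchy–Schwarz inequality now gives $s(x)\le(\nu,\nu)$.

Assume that equality holds. Then $\nu'=\nu$ and (2) consists of equalities. So $\mu-\mu'$ is a sum of coroots of $M$, and is therefore orthogonal to $\mu$. As $\mu$ and $\mu'$ have the same length, $\mu'=\mu$.

Moreover, each $D_r$ is weakly admissible and so comes from a subrepresentation $V_r\subset V$. By the comparison isomorphism, the flag $(V_r)$ lies in the $G$-orbit $G/P$ of the flag defined by $\nu$. Since $G(\mathbb Q_p)$ is transitive on $(G/P)(\mathbb Q_p)$, some $g^{-1}\rho_xg$ takes values in $P$.

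Its projection $\rho_M$ to $M$ has Hodge–Tate cocharacter $\mu$. As $\rho_\mu$ is central in $M$, the product $\rho_M\rho_\mu^{-1}$ is a crystalline representation with all Hodge–Tate weights $0$. It is trivial because $k$ is algebraically closed. Finally, the Hodge–Tate cocharacter of $g^{-1}\rho_xg$ is a cocharacter of $P$ that lifts $\mu$. It is thus $P$-conjugate to $\mu$, and $\xi(x)=g\xi_0$. ∎

**Proposition 3.2.** *If $S$ has semistable reduction, then*
$$K\cap g\,tU(\mathbb Q_p)\,g^{-1}\ne\emptyset\quad\text{for every }g\in G(\mathbb Q_p).\tag{3}$$

*Proof.* Let $Y$ be a semistable model. Proposition 2.1, applied to the conjugate of $(T,\mu)$ by $g$, gives a framed special point $x$. It satisfies $\xi(x)=g\xi_0$, and $s(x)=(\nu,\nu)$ by the Shimura–Taniyama formula. Let $z\in Y(k)$ be its specialization, and let $Y_0$ be as in Lemma 2.3.

As in [V2, proof of 4.1], let $\tilde Y$ be the normalization of the closure of the graph of $Y_{0,L}\to\mathcal M$ in $Y_0\times\mathcal M$. By the Néron–Ogg–Shafarevich criterion, $\tilde Y\to Y_0$ is proper. It is birational and $Y_0$ is normal, so its fibres are connected.

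On the fibre over $z$, the $\ell$-adic Tate module of the universal abelian scheme is constant. After descent to a finite field, the Frobenius operators at the closed points of this fibre are therefore powers of one operator. So the Newton polygon is constant on the fibre.

By Grothendieck's specialization theorem [Ka, 2.3.1], the locus $s<(\nu,\nu)$ is closed in $\tilde Y_k$. Its image in $Y_0$ is closed and does not contain $z$. Let $\mathfrak U$ be a connected affine neighbourhood of $z$ in the $p$-adic completion of $Y_0$ that avoids this image. Its generic fibre $\mathfrak U_L$ is a connected affinoid, because $\mathfrak U$ is regular. By Lemma 3.1, every framed point $x'$ of $\mathfrak U_L$ satisfies $s(x')=(\nu,\nu)$ and $\xi(x')\in G(\mathbb Q_p)\xi_0$.

We claim that $\xi(x')\in Kg\xi_0$. By [CS, 2.1.2], the map $\xi$ comes from a morphism of adic spaces from the Shimura variety of infinite level at $p$ to a Grassmannian. This morphism is $G(\mathbb Q_p)$-equivariant and invariant under the Hecke action away from $p$.

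The set $G(\mathbb Q_p)\xi_0$ is a finite union of compact $K$-orbits of $E$-rational points. Congruence modulo a high power of $p$, relative to a $K$-stable lattice, gives disjoint, $K$-stable, quasi-compact open neighbourhoods of these orbits. Their inverse images descend to disjoint quasi-compact open subsets of $\mathfrak U_L$. Together these contain all classical points, so they cover $\mathfrak U_L$. The claim follows from connectedness.

The special fibre of $\mathfrak U$ is reduced, so there is a point $x'\in\mathfrak U(W)$. We frame it so that $\xi(x')=g\xi_0$. By Lemma 3.1, $g^{-1}\rho_{x'}g$ is a representation of the whole group ${\rm Gal}_L$ in $P$, with projection $\rho_\mu$. If $\psi(\tau)=\zeta$, then $\rho_{x'}(\tau)$ belongs to the intersection (3). ∎

## 4. A Lemma on Compact Subgroups

This section is purely group-theoretic.

**Lemma 4.1.** *Let $K$ be a compact subgroup of $G(\mathbb Q_p)$ that satisfies (3). Then $K^{\rm sc}$ contains the pro-$p$ radical of an Iwahori subgroup. If $H$ is split, then it contains an Iwahori subgroup.*

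*Proof.* Let $W_0$ be the relative Weyl group of $H$. Put $t_w:=wtw^{-1}$ for $w\in W_0$. These elements generate a finite subgroup $\Theta\subset T(\mathbb Q_p)$ of order prime to $p$. Formula (1) has two consequences.

*(a)* If $\langle\alpha,w\nu\rangle=0$, then $\alpha(t_w)=1$. Otherwise $\alpha(t_w)$ has order at least $p-1\ge6$, since the exponent in (1) is nonzero and has absolute value at most $(q-1)/(p-1)$.

*(b)* Let each of $\alpha,\alpha'$ be an absolute root of $H$ or $0$. If they agree on $\Theta$, then they agree on the maximal split torus.

To see (b), note that the difference of the two exponents has the form $\sum d_ip^i$ with $|d_i|\le2$. It is divisible by $q-1$ only if all $d_i$ vanish. So $\alpha-\alpha'$ annihilates $W_0\nu$. This orbit spans the rational cocharacters of the maximal split torus of $H$, as $\nu$ is nontrivial on every simple factor.

We work in the building of $H$ over $\mathbb Q_p$. Let $\mathcal A$ be the apartment of $T$. For a half-apartment $\mathfrak a\subset\mathcal A$, let $U_{\mathfrak a}$ be the subgroup fixing $\mathfrak a$ in the root group of the corresponding nondivisible root. Let $\bar U_{\mathfrak a}$ be its quotient by the group attached to the next larger half-apartment. We write $-\mathfrak a$ for the opposite half-apartment.

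*Step 1. Every Borel subgroup of $H$ has the form $gBg^{-1}$, with $g\in H^{\rm sc}(\mathbb Q_p)$ and $g\Theta g^{-1}\subset K$.*

It suffices to treat $B$ itself. Let $U_B$ be its unipotent radical. Conjugate $K$ by $U_B(\mathbb Q_p)$ so that $\Sigma:=\{w:t_w\in K\}$ is as large as possible. Let $\Theta'$ be generated by the $t_w$ with $w\in\Sigma$, and let $M'$ be the centralizer of the corresponding $w\nu$.

Let $w\in W_0$ be such that $w\nu$ is dominant for $B\cap M'$, and put $U_w:=wUw^{-1}$. By (3), the set $K\cap t_wU_w(\mathbb Q_p)$ is a torsor under the pro-$p$ group $K\cap U_w(\mathbb Q_p)$. The group $\Theta'$ acts on it by conjugation and has order prime to $p$, so it fixes an element $ut_wu^{-1}$, with $u\in U_w(\mathbb Q_p)$.

As $u$ is unique, it centralizes $\Theta'$. Hence $u\in M'\cap U_w\subset U_B$, by (a). Maximality gives $w\in\Sigma$, and in particular $t_w$ is central in $M'$. Every $t_{w'}$ is conjugate to such a $t_w$ under the Weyl group of $M'$. Thus $\Sigma=W_0$.

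From now on we assume that $\Theta\subset K$, and we choose a point $y$ fixed by $K$.

*Step 2. We have $y\in\mathcal A$, and every alcove lies in an apartment $g\mathcal A$ with $g\Theta g^{-1}\subset K$.*

By (a), $\Theta$ fixes no nontrivial element of any $\bar U_{\mathfrak a}$. So it fixes no alcove outside $\mathcal A$ that has a panel in $\mathcal A$. By convexity, its fixed set is $\mathcal A$.

Each apartment $g\mathcal A$ given by Step 1 therefore contains $y$. It then contains the sector with vertex $y$ and direction $gBg^{-1}$. These sectors cover the building.

*Step 3. The action at a panel.*

Let $\pi$ be a panel in the wall of $\mathfrak a$, and let $\Omega$ be the set of alcoves containing $\pi$. Let $C^+\subset\mathfrak a$ and $C^-\subset-\mathfrak a$ be the two of them in $\mathcal A$. The parahoric subgroup of $\pi$ in $H(\mathbb Q_p)$ contains the image of $\Theta$. It acts on $\Omega$ through ${\rm PGL}_2(q')$ acting on the projective line, or through ${\rm PGU}_3(q')$ acting on the isotropic points, for a power $q'$ of $p$. The unipotent radical of the stabilizer of $C^\pm$ is $\bar U_{\pm\mathfrak a}$.

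Choose $\theta=t_w$ such that $w\nu$ is not parallel to the wall. By (a), each of $\theta,\dots,\theta^5$ fixes exactly the two points $C^\pm$ of $\Omega$.

Let $C\in\Omega$, and take $g\mathcal A\supset C$ as in Step 2. Some $h\in H^{\rm sc}(\mathbb Q_p)$ maps $(\mathcal A,C^+)$ to $(g\mathcal A,C)$. Then $h$ fixes $\pi$, and $g^{-1}h$ normalizes $\Theta$. So $\theta_C:=h\theta h^{-1}$ lies in $K$. We take $\theta_{C^+}=\theta$. Let $Q$ be the permutation group of $\Omega$ generated by the $\theta_C$. We claim that
$$Q\supset\bar U_{\mathfrak a}\quad\text{or}\quad Q\supset\bar U_{-\mathfrak a}.\tag{4}$$

Suppose first that $Q$ fixes a point $C_0$, necessarily $C^+$ or $C^-$. The $\theta_C$ with $C\ne C_0$ act as distinct permutations, and they are conjugate under the stabilizer of $C_0$. So they agree modulo its unipotent radical, which has order $|\Omega|-1$. Their quotients exhaust this radical, and (4) holds.

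Suppose now that $Q$ has no fixed point. Counting the elements $\theta_C^j$ with $1\le j\le5$ gives
$$|Q|>\tfrac52|\Omega|.\tag{5}$$

By Dickson's theorem [Hu, II.8.27], a subgroup of ${\rm PGL}_2(q')$ without fixed point is cyclic or dihedral of order at most $2(q'+1)$, or is $A_4$, $S_4$, or $A_5$, or is conjugate to ${\rm PSL}_2(q_0)$ or ${\rm PGL}_2(q_0)$ for a subfield $\mathbb F_{q_0}$. The first case contradicts (5). The second is impossible because $\theta$ has order at least $6$ in $Q$.

In the third case, the multiplier $m$ of $\theta_C$ at $C$ does not depend on $C$. A point $C$ rational over $\mathbb F_{q_0}$ gives $m^{q_0}=m$, and any other point gives $m^{q_0}=m^{-1}$. Since $m^2\ne1$, we get $q_0=q'$, and (4) holds.

In the unitary case, $\theta_C$ has three distinct eigenvalues, and its only nonisotropic eigenline is orthogonal to $C$. So $Q$ fixes no nonisotropic line and is irreducible. We use Mitchell's classification (see [Mit] and [BHR, Tables 8.5, 8.6]). For $p\ge7$, an irreducible subgroup of ${\rm PGU}_3(q')$ not containing ${\rm PSU}_3(q')$ lies in one of the following:

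- the normalizer of a torus, of order at most $6(q'+1)^2$;
- the group ${\rm SO}_3(q')$ or a unitary group over a proper subfield, of order less than $q'^3$;
- a group of order at most $360$.

As $|\Omega|=q'^3+1$ and $q'\ge7$, each of these contradicts (5). This proves (4).

*Step 4. If $Q\supset\bar U_{\mathfrak a}$, then $K^{\rm sc}\cap U_{\mathfrak a}$ maps onto $\bar U_{\mathfrak a}$.*

Let $\Gamma\subset H^{\rm sc}(\mathbb Q_p)$ be the pro-$p$ radical of the Iwahori subgroup of $C^+$. Put $\Delta:=K^{\rm sc}\cap\Gamma$. This group is stable under $\Theta$.

Let $c$ be a word in the $\theta_C$ with image $\bar u\in\bar U_{\mathfrak a}$. The commutator $[\theta,c]$ lifts canonically to an element of $K^{\rm sc}$ that fixes $C^+$ and has image $[\theta,\bar u]$. These images exhaust $\bar U_{\mathfrak a}$, since $\theta$ acts on it without nontrivial fixed points. The index of $\Gamma$ in the Iwahori subgroup is prime to $p$. Hence $\Delta$ maps onto $\bar U_{\mathfrak a}$.

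Let $(\Gamma_r)_{r>0}$ be the Moy–Prasad filtration at a point of $C^+$ so close to the interior of $\pi$ that $\Gamma/\Gamma_{r_0}=\bar U_{\mathfrak a}$ for some $r_0$. Let $r\ge r_0$. The group $U_{\mathfrak a}\Gamma_r/\Gamma_{r+}$ is the direct product of the image of $U_{\mathfrak a}$ and a central subgroup coming from the torus and the other root groups. By (b), these two factors have no common $\Theta$-composition factor.

By Goursat's lemma, the image of $\Delta\cap U_{\mathfrak a}\Gamma_r$ is the product of its intersections with the two factors. So every element of $\Delta\cap U_{\mathfrak a}\Gamma_r$ can be moved into $U_{\mathfrak a}\Gamma_{r+}$ by an element of $\Delta\cap\Gamma_r$. Starting at $r_0$ and passing to the limit proves the assertion.

*Step 5. The Iwahori subgroup.*

If $y$ lies in the interior of $\mathfrak a$, then $Q$ fixes $C^+$, the alcove of $\Omega$ nearest to $y$. So the first alternative of (4) holds for $\mathfrak a$ and for all larger half-apartments. As $K^{\rm sc}$ is closed, Step 4 gives $U_{\mathfrak a}\subset K^{\rm sc}$. If $y$ lies on the wall of $\mathfrak a$, it follows that $K^{\rm sc}$ contains $U_{\mathfrak a}$ or $U_{-\mathfrak a}$.

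Among the alcoves $C\subset\mathcal A$ with $y\in\overline C$, choose one that minimizes the number of $\mathfrak a\supset C$ with $U_{\mathfrak a}\not\subset K^{\rm sc}$. No such $\mathfrak a$ is bounded by a wall of $C$, since crossing that wall would lower the number.

So, in the reductive quotient at $y$, we have obtained all simple root groups of the Borel subgroup defined by $C$. For $p\ge5$ these generate the $\mathbb F_p$-points of its unipotent radical (see [Ho, Lemma 7]). Hence $U_{\mathfrak a}\subset K^{\rm sc}$ for all $\mathfrak a\supset C$.

These groups topologically generate the pro-$p$ radical of the Iwahori subgroup of $C$. Indeed, by the Iwahori factorization only the torus part needs checking, and this reduces to the subgroups ${\rm SL}_2$ and ${\rm SU}_3$ attached to the simple roots. There the product of an upper and a lower unipotent matrix yields the diagonal entries $1+x$ and $1+x+x\bar x/4$, respectively, for any $x$ in the maximal ideal. These generate the principal units topologically.

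Finally, let $H$ be split. For each root $\alpha$ there is a $w$ with $\langle\alpha,w\mu\rangle=1$, and then
$$t_wt_{s_\alpha w}^{-1}=\alpha^\vee\big(\zeta^{(q-1)/(p-1)}\big).$$
These elements generate the prime-to-$p$ part of the compact torus of $H^{\rm sc}$. So $K^{\rm sc}$ contains the Iwahori subgroup of $C$. ∎

**Remark 4.2.** Lemma 4.1 is false for $p=3$ and $p=5$. For $G={\rm GL}_2$, take the inverse image in ${\rm GL}_2(\mathbb Z_p)$ of a dihedral group of order $8$ in ${\rm PGL}_2(3)$, or of $S_4\subset{\rm PGL}_2(5)$.

## 5. Proofs of Theorems 1.2 and 1.3

We now drop the assumptions on $p$ and $H$ made in Section 3.

**Proposition 5.1.** *If $S$ has good reduction, then every point $y_H$ of the building of $H$ over $\mathbb Q_p$ that is fixed by $K$ is hyperspecial.*

*Proof.* We work in buildings over $L$. Lift $y_H$ to a point $y$ of the extended building of $G$ that is fixed by $K$ and $\sigma$.

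By [La, 2.2.1], there is a $G(L)$- and $\sigma$-equivariant map $j$ from this building to the space of norms on $V\otimes L$. It sends the apartment of each maximal split torus into an apartment, compatibly with translations by real cocharacters. The balls of $j(y)$ have the form $\Lambda_r\otimes W$, where the $\Lambda_r\subset V$ are $K$-stable lattices.

We first construct a special point. By Lang's theorem, $y_H$ lies in the closure of a $\sigma$-stable alcove $C$. Let $I^+\subset H^{\rm sc}(L)$ be the pro-unipotent radical of its Iwahori subgroup. For each panel of $C$, the group $I^+$ acts on the alcoves containing this panel through a quotient isomorphic to $k$. It maps onto the product of these quotients.

By Lang's theorem again, some $\sigma$-fixed $\gamma\in I^+$ has nonzero image in each quotient (this is the affine genericity condition of [GR]). The condition is open, so we may take $\gamma$ regular semisimple. In the reductive quotient at any face of $C$, the element $\gamma$ is regular unipotent and so lies in only one Borel subgroup. Thus its fixed set agrees with $\overline C$ near every point of $\overline C$. By convexity, it equals $\overline C$.

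Let $T$ be a maximal torus of $G$ that centralizes $\gamma$. Then $T(L)$ preserves $\overline C$. Let $\mu\in\{\mu\}$ be a cocharacter of $T$, and let $x$ and $\beta$ be as in Proposition 2.1 and Lemma 2.2.

The bounded group $r_\mu(R(W))$ lies in the kernel of the Kottwitz homomorphism, so it fixes $C$ pointwise. It has trivial image in the factors of $G^{\rm ad}$ outside $H$. Hence it fixes $y$. Lemma 2.2 now shows that the $D(\Lambda_r)$ are the balls of $j(y)$ and the $\varphi^{-1}D(\Lambda_r)$ are the balls of $j(\beta y)$.

Let $Y$ be a smooth model, and let $z\in Y(k)$ be the specialization of $x$. By Lemma 2.3, the chain of isogenies $(A_{\Lambda_r})_r$ extends to a neighbourhood of $z$. Since $z$ lifts to a $W$-point, the reduction of the chain at $x$ lifts to $W$. The Hodge filtration of this lift is a single $L$-subspace ${\rm Fil}\subset D$ such that
$$\varphi^{-1}D(\Lambda_r)=({\rm Fil}\cap D(\Lambda_r))+pD(\Lambda_r)\quad\text{for all }r.\tag{6}$$
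Choose a basis of $D$ that splits the norm $j(y)$ and contains a basis of ${\rm Fil}$. By (6), the norm $j(\beta y)$ is obtained from $j(y)$ by multiplying the other basis vectors by $p$.

Choose an apartment that contains $y$ and $\beta y$ and whose projection contains $C$. Write $\beta y=y+\lambda$, where $\lambda$ is a real cocharacter and translations are normalized so that $\eta(p)$ translates by $\eta$. The relative position of two norms does not depend on the common splitting basis. Therefore all weights of $\lambda$ on $V$ are $0$ or $1$. Since ${\rm Lie}(G)\subset{\rm End}(V)$, we get
$$\langle a,\lambda\rangle\in\{0,\pm1\}\quad\text{for every relative root }a\text{ of }G_L.\tag{7}$$

Let $H_1$ be an $L$-simple factor of $H_L$ on which $\mu$ is nontrivial. We check that $\lambda$ is nontrivial on $H_1$.

Let $V'$ be an irreducible $G_L$-summand of $V\otimes L$ on which $H_1^{\rm sc}$ acts nontrivially. The class $\{\mu\}$ is defined over $L$. So if $\mu$ is nontrivial on an $L$-simple factor, it is nontrivial on all its geometric factors. As $\mu$ has only two weights on $V$, it follows that $\mu$ is trivial on every other simple factor acting on $V'$. Hence so are $\beta$ and $\lambda$.

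If $\lambda$ were also trivial on $H_1$, it would have a single weight on $V'$, equal to $0$ or $1$. But
$$\langle\det\nolimits_{V'},\lambda\rangle=v_p(\det(\beta|V'))=\langle\det\nolimits_{V'},\mu\rangle$$
lies strictly between $0$ and $\dim V'$. So $\lambda$ is nontrivial on $H_1$.

Both $y_H$ and $\beta y_H$ lie in $\overline C$, so no wall lies strictly between them. For a nondivisible root $a$, the values of $a$ on consecutive walls differ by at most $1$, and they differ by exactly $1$ only if the root group of $a$ has dimension $1$. By (7), whenever $\langle a,\lambda\rangle\ne0$, this root group has dimension $1$ and $y_H$ lies on a wall of direction $a$.

Every Weyl orbit of roots of $H_1$ spans, so it contains such an $a$. Hence $H_1$ is split.

The roots with $\langle a,\lambda\rangle\ne0$ also generate the root lattice of $H_1$. To see this, make $\lambda$ dominant and add up simple roots along the paths of the Dynkin diagram that start at a simple root not annihilating $\lambda$. So the component of $y_H$ in $H_1$ is a special vertex.

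The $\sigma$-conjugates of the factors $H_1$ exhaust $H_L$, and $\sigma$ fixes $y_H$. Thus $H_L$ is split and $y_H$ is special over $L$. This means that $y_H$ is hyperspecial. ∎

**Remark 5.2.** For the modular curve of level $\Gamma_0(p)$, the argument reduces to the classical fact that an isogeny with kernel $\alpha_p$ does not lift to $W$. Lifting obstructions of this kind on parahoric local models are studied in [O]. The purity theorem in Lemma 2.3 is what makes such an obstruction apply to an arbitrary smooth model.

**Conclusion 5.3.** Theorem 1.3 follows from Proposition 3.2 and Lemma 4.1, since a compact subgroup of $H^{\rm sc}(\mathbb Q_p)$ that contains an Iwahori subgroup is parahoric.

Assume that $S$ has good reduction. The fixed set of $K$ is nonempty and convex, and it consists of hyperspecial vertices by Proposition 5.1. So it is one hyperspecial point $y_H$, and $H$ is unramified. This is Theorem 1.2(a).

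Let now $p\ge7$. By Theorem 1.3, $K^{\rm sc}$ contains the pro-$p$ radical of the Iwahori subgroup of an alcove. So its fixed set is a closed face of this alcove. The group $K$ preserves this face and fixes its barycentre. The face is therefore $\{y_H\}$.

Let $\mathcal H$ be the reductive model of $H^{\rm sc}$ at $y_H$. Then $K^{\rm sc}$ is the inverse image of a subgroup $Q\subset\mathcal H(\mathbb F_p)$ that contains a maximal unipotent subgroup $\bar U$ and lies in no proper parabolic subgroup.

We finish with an argument of Tits. Let $\bar T\bar U$ be a Borel subgroup, and let $Q_0$ be generated by the root subgroups contained in $Q$. By the Bruhat decomposition, $Q$ is generated by $\bar U$ and by elements normalizing the torus. So $Q$ normalizes the parabolic subgroup $Q_0\bar T$, and is therefore contained in it. Thus $Q_0\bar T=\mathcal H(\mathbb F_p)$. Then $Q_0$ is normal and contains all root subgroups. These generate $\mathcal H(\mathbb F_p)$, as $\mathcal H$ is simply connected. So $K^{\rm sc}=\mathcal H(\mathbb Z_p)$, which is Theorem 1.2(b).

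In the situation of Corollary 1.4 we have $H^{\rm sc}=G^{\rm der}$. A smooth or semistable model has a $W$-point $x$, and the similitude of $\rho_x$ is the cyclotomic character. So $K$ maps onto $\mathbb Z_p^\times$. The compact group $K$ stabilizes the facet of $K^{\rm sc}$, and $\pi_1(G)=\mathbb Z$. Hence $K$ lies in the parahoric subgroup of $G(\mathbb Q_p)$ attached to this facet. The two groups have the same intersection with $G^{\rm der}$ and the same image in $\mathbb Z_p^\times$, so they are equal. Together with (i) of Section 1, this proves the corollary. ∎
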